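\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\cind}{\text{\upshape c-ind}}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
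\newcommand{\oo}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\hG}{\widehat G}
\newcommand{\hL}{\widehat L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\IndPerf}{IndPerf}
\DeclareMathOperator{\IndCoh}{IndCoh}

\title{Categorical local Langlands for $\GL_n$ over the whole generic locus
with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the categorical conjecture of Fargues and Scholze for $\GL_n$ over the
locus of all generic (weakly Langlands--Shahidi) parameters, with integral
coefficients and for every $\ell\neq p$. The equivalence and the Hecke operators
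of tilting modules are $t$-exact. Conversely, the standard Hecke operator is
$t$-exact at no other parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$,
let $\ell\neq p$ be a prime, and let $G=\GL_n$. We take coefficients in an algebra
$\Lambda$ over $O=\mathbb Z_\ell[\sqrt q,\mu_{p^\infty}]$.

Fargues and Scholze \cite{FS} embed the smooth representations of $G(E)$ into the
category $\D(\Bun_G,\Lambda)$ of lisse sheaves on the stack of rank $n$ bundles on
the Fargues--Fontaine curve. Each representation $V$ of $\hG=\GL_n$ gives a Hecke
operator $T_V$. These operators extend to the spectral action
$\mathcal F\mapsto\mathcal F*-$ of the perfect complexes on the stack $\Par$ of
$L$-parameters. Fix a Whittaker datum $(U_G,\psi)$ and let $\W$ be the extension
by zero of $\cind_{U_G(E)}^{G(E)}\psi$ from the stratum of the trivial bundle.

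\begin{conj}[\cite{FS}]\label{conj}
There is an equivalence $\IndCoh^{\mathrm{qc}}_{\Nilp}(\Par)\simeq\D(\Bun_G,\Lambda)$
which is linear for the spectral action and sends $\oo$ to $\W$.
\end{conj}

Both sides are linear over the coarse moduli space $\Par^{\mathrm{coarse}}$, whose
geometric points are the semisimple parameters. So the conjecture can be studied
over open subschemes of it. Write a semisimple parameter as a sum
$\varphi=\varphi_1\oplus\dots\oplus\varphi_t$ of irreducible ones, and consider the
conditions
\[
\text{(a)}\quad\varphi_s\not\cong\varphi_{s'}(1)\ \text{ for }s\neq s',\qquad\qquad
\text{(b)}\quad\varphi_s\not\cong\varphi_{s'}\ \text{ for }s\neq s'.
\]
Parameters satisfying both are said to be of Langlands--Shahidi type. Zou
\cite{Zou}, building on Nguyen \cite{Ngu}, proved Conjecture~\ref{conj} over this
locus, and showed that the equivalence is $t$-exact. Condition (b) is essential to
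that proof. It makes the stabilizers tori, and it makes the sheaves on different
Harder--Narasimhan strata orthogonal to each other.

In this paper we remove (b). Parameters satisfying (a) are called \emph{generic},
or of weakly Langlands--Shahidi type \cite[Definition 6.2]{HL}. The trivial
parameter is an example whenever $q\neq1$ in the coefficient field. The stabilizer
is now an arbitrary product of general linear groups, the fiber of $\Par$ is a
nilpotent cone modulo this group, and the strata are glued nontrivially. The generic
parameters form an open subscheme $\Gen\subset\Par^{\mathrm{coarse}}$. Let
$\Par^\gen$ be its preimage and $\D^\gen(\Bun_G,\Lambda)$ the localization of
$\D(\Bun_G,\Lambda)$ over it.

\begin{thm}\label{thm:A}
For all $n$, all $\ell\neq p$ and all $O$-algebras $\Lambda$, the functor
$\mathcal F\mapsto\mathcal F*\W$ is an equivalence
\[
\IndPerf^{\mathrm{qc}}(\Par^\gen)\simeq\D^\gen(\Bun_G,\Lambda).
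\]
\end{thm}

Over $\Gen$ the nilpotent singular support condition is the zero section
(Lemma~\ref{lem:nilp}). By \cite[Theorem VIII.2.9]{FS}, Theorem~\ref{thm:A} is
therefore Conjecture~\ref{conj} over $\Gen$.

We give $\D^\gen(\Bun_G,\Lambda)$ the perverse $t$-structure. On the spectral side
we take the $t$-structure whose connective part is generated, over each affine open
of $\Gen$, by the tilting modules of $\hG$. In characteristic $0$ this is the
standard $t$-structure.

\begin{thm}\label{thm:B}
For every $O$-algebra $\Lambda$ and every tilting module $V$, the functor $T_V$ is
$t$-exact on $\D^\gen(\Bun_G,\Lambda)$. The equivalence of Theorem~\ref{thm:A} is
$t$-exact.
\end{thm}

For $\GL_n$ this proves the $t$-exactness of Hecke operators conjectured by Hansen
\cite[Conjecture 2.4.1]{Han} and by Hamann and Lee \cite[Conjecture 6.4]{HL}. The
range of parameters is optimal, as was expected in \cite{CHZ}.

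\begin{thm}\label{thm:C}
For a semisimple parameter $\varphi$ over an algebraically closed $O$-field, the
following are equivalent.
\begin{enumerate}
\item $\varphi$ is generic.
\item $\Nilp$ is zero at every point of $\Par$ above $\varphi$.
\item $T_\std$ is $t$-exact on the category of sheaves with parameter $\varphi$.
\end{enumerate}
\end{thm}

We do not prove Conjecture~\ref{conj} at any non-generic parameter. By
Theorem~\ref{thm:C}, the exactness on which our method rests fails there.

Other results beyond the Langlands--Shahidi locus are the following. For
$\Lambda=\overline{\mathbb Q}_\ell$, Hansen and Mann \cite{HM} deduce all of
Conjecture~\ref{conj} from a compatibility of Whittaker coefficients with Eisenstein
series, which is work in progress of theirs with Hamann. Under that hypothesis, and
with the same coefficients, Castro \cite{Cas} describes the equivalence at generic
parameters and proves $t$-exactness. Yang and Zhu \cite{YZ} prove exactness of Hecke
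operators at generic unramified parameters for more general groups, in the schematic
category of Zhu. With torsion coefficients that category is equivalent to
$\D(\Bun_G)$, but linearity of the equivalence for the spectral action is left as a
conjecture in \cite{GHILZ}. Our proofs use none of these results or hypotheses.

\subsection*{Structure of the proof}
As in \cite{Zou}, we reduce to a single parameter
$\varphi=\bigoplus\rho_i^{\oplus m_i}$ (Section~\ref{sec:red}), and we use local
Langlands in families and the case of irreducible $\varphi$. The remaining steps are
different. The fiber of $\Par$ over $\varphi$ is $\N/S$, where $S=\prod\GL_{m_i}$ and
$\N$ is its nilpotent cone. The irreducible representations on the strata give
sheaves $\nabla(\lambda)$ indexed by the dominant weights of $S$, as in the picture of
\cite[\S2.3]{Han} and \cite{Cas}.

Following an idea of Hamann \cite{Ham}, we compute Hecke operators by writing
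$\nabla(\lambda)$ as an Eisenstein series. A minuscule operator then produces
Eisenstein series whose weights are almost dominant, and a calculation with two
factors makes them dominant. Hence tilting modules preserve the class of iterated
extensions of the $\nabla(\lambda)$ (Section~\ref{sec:hecke}). This gives
$t$-exactness and essential surjectivity.

For full faithfulness we compare two vector spaces of the same dimension: the
sections of a tilting bundle $U$ on $\N/S$, and the maps
$\nabla(0)\to U*\nabla(0)$. The sections that give a nonzero map are closed under
tensor product. One such section vanishes on the complement of the regular orbit, and
the Nullstellensatz then shows that every nonzero section gives a nonzero map
(Section~\ref{sec:proof}).

\subsection*{Notations and conventions}
\begin{itemize}
\item $k$ is an algebraically closed $O$-field. A \emph{parameter} is a semisimple
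representation of $W_E$ over $k$, unless we say otherwise. The parameter of an
irreducible representation is the one of \cite{FS}.
\item A \emph{tilting module} of a product of general linear groups is a direct
summand of a finite sum of tensor products of exterior powers of the standard
representations and their duals. Over $k$ this is the usual notion \cite{Don93}.
\item All categories decompose over the connected components of
$\Par^{\mathrm{coarse}}$. We work on one component $\Spec Z$ at a time, where $Z$ is
of finite type over $O$. Categories over $\Lambda$ are obtained from those over $O$
by base change.
\item The tilting modules $V$ of $\hG$ generate $\Perf(\Par)$. For these,
$R\Gamma(\Par,V)$ is a finite $Z$-module in degree $0$, compatibly with change of
coefficients \cite[Theorem VIII.3.6, \S VIII.5]{FS}.
\item $i_b$ is the inclusion of the stratum of $b\in B(G)$. As in \cite{Han,Zou} we
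put $i_{b!}^\ren\pi=i_{b!}(\pi\otimes\delta_b^{-1/2})[-\langle2\rho_G,\nu_b\rangle]$,
and $i_b^{\ren*}$ is normalized so that $i_b^{\ren*}i_{b!}^\ren=\mathrm{id}$. We call
$i_b^{\ren*}X$ a \emph{stalk} of $X$. The parameter of $i_{b!}^\ren\pi$ is the sum of
the parameters of the factors of $\pi$ \cite[Theorem IX.7.2]{FS}.
\item An object is connective for the perverse $t$-structure if its stalks lie in
degrees $\leq0$. The connective part is generated by the compact objects
$i_{b!}^\ren\cind_K^{G_b(E)}\Lambda$, with $K$ open and pro-$p$. This $t$-structure is
non-degenerate and compatible with filtered colimits \cite[\S1.2]{Han}.
\item $T_\std$ raises the degree of bundles by one.
\end{itemize}

\section{Generic parameters for $\GL_n$}

\begin{defn}
A parameter is \emph{generic} if it has no direct summand $\rho\oplus\rho(1)$ with
$\rho$ irreducible.
\end{defn}

This is condition (a). The non-generic locus is the union of the images of the maps
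$(\alpha,\beta)\mapsto\alpha\oplus\alpha(1)\oplus\beta$ with $\alpha\neq0$. These maps
of coarse spaces are finite \cite[Corollary 2.4]{DHKM}, so $\Gen$ is open.

\begin{lem}\label{lem:nilp}
A parameter $\varphi$ is generic if and only if $\Nilp$ is zero at every point above
$\varphi$.
\end{lem}

\begin{proof}
The fiber of $\Nilp$ at a representation $\varphi'$ consists of the equivariant maps
$N\colon\varphi'\to\varphi'(1)$ that are nilpotent on the underlying space. If
$N\neq0$, it embeds $\ker N^2/\ker N\neq0$ into $(\ker N)(1)$. So the
semisimplification of $\varphi'$ is not generic. Conversely, a summand
$\rho\oplus\rho(1)$ of $\varphi$ gives a nonzero $N$ of square zero.
\end{proof}

\begin{notn}\label{notn}
Let $\varphi=\bigoplus_i\rho_i^{\oplus m_i}$ be generic, with the $\rho_i$ irreducible,
distinct and of dimension $r_i$. Put $S=\prod_i\GL_{m_i}$, with diagonal torus $T_S$
and standard representations $M_i$. We embed $S$ in $\hG$ by
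$\bigoplus M_i^{\oplus r_i}$. Put $\s=\prod_{m_i>1}\mathfrak{gl}_{m_i}$, and let
$\N\subset\s$ be the nilpotent cone. Let $x_i$ be the tautological endomorphism of
$M_i$ on $\s/S$, with $x_i=0$ if $m_i=1$. Let $(R,\m)$ be the completed local ring of
$Z\otimes_Ok$ at $\varphi$, and $\X$ the formal completion of $\Par_k$ along the fiber
over $\varphi$.
\end{notn}

\begin{lem}\label{lem:local}
\begin{enumerate}
\item There is a complete noetherian local $k$-algebra $R_0$, with trivial $S$-action,
such that $\X\cong(\s^\wedge_\N\times\Spf R_0)/S$. The universal representation has
underlying bundle $\bigoplus M_i^{\oplus r_i}$.
\item For a tilting module $U$ of $S$, the complex $\Gamma(U)=R\Gamma(\X,U)$ is a
finite free $R$-module in degree $0$. The space
$\Gamma(U)/\m=(\oo(\N)\otimes U)^S$ has dimension $\dim U^{T_S}$. For a tilting module
$V$ of $\hG$ we have $\Gamma(V|_S)=R\Gamma(\Par,V)\otimes_ZR$.
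\item For each $i$ and each $a\geq0$, some $g\in k[W_E]$ acts on the universal
representation over $\N/S$ by $x_i^a$ on the first copy of $M_i$, and by zero on all
other summands.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[\S VIII.1]{FS}, our component of $\Par$ is a moduli stack of representations
of a finitely generated discrete group $\Pi$, which is dense in a quotient of $W_E$.
Tate duality and the vanishing of the Euler characteristic give
\[
\dim\Ext^1(\rho_i,\rho_j)=\dim\Hom(\rho_i,\rho_j)+\dim\Hom(\rho_j,\rho_i(1)).
\]
This is zero for $i\neq j$. Let $J\subset k[\Pi]$ be the annihilator of $\varphi$.
It follows that
\[
\mathcal A=\varprojlim_a k[\Pi]/J^a\cong\prod_i\mathrm{Mat}_{r_i}(A_i),
\]
where $A_i$ is a complete local algebra with $\dim\Ext^1(\rho_i,\rho_i)$ generators.
Its abelianization is the deformation ring of $\rho_i$. If $m_i>1$, then
$\rho_i\not\cong\rho_i(1)$. In this case there is one generator and
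$H^2(W_E,\mathrm{ad}\,\rho_i)=0$, so $A_i=k[[x_i]]$.

Consider a family of representations over a noetherian ring, all of whose geometric
fibers have semisimplification $\varphi$. It is killed by a power of $J$. By Morita
equivalence it is the same as a collection of vector bundles $M_i$ of rank $m_i$, with
an action of $A_i$ in which the maximal ideal is nilpotent. This proves (1), with
$R_0$ the completed tensor product of the $A_i^{\mathrm{ab}}$ for $m_i=1$. It also
proves (3), since $k[\Pi]$ surjects onto each $\mathcal A/J^a$.

For (2), recall that in every characteristic $\oo(\s)$ is free over the polynomial
ring $\oo(\s)^S$, that its fiber $\N$ at the origin is integral, and that $\oo(\s)$
and $\oo(\N)$ have good filtrations \cite{Don88}, \cite[\S\S7--8]{Jan04}. So
$\oo(\s)\otimes U$ and $\oo(\N)\otimes U$ have no higher $S$-cohomology. Hence
$(\oo(\s)\otimes U)^S$ is a free graded $\oo(\s)^S$-module with fiber
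$(\oo(\N)\otimes U)^S$. Its rank is $\dim U^{T_S}$, as one sees on a regular
semisimple fiber $S/T_S$. By (1), $\Gamma(U)$ is the base change of this module to
$R'=(\oo(\s)^S)^\wedge\widehat\otimes R_0$. On the other hand, $R\Gamma(\X,V)$ is the
$\m$-adic completion of the finite module $R\Gamma(\Par_k,V)$, since both are computed
by the limit of the Koszul complexes on powers of generators of $\m$. The case of
trivial $V$ shows that $R'=R$.
\end{proof}

Put $U_\xi=\bigotimes_i\End(M_i)$ and
$\xi=\bigotimes_ix_i^{m_i-1}\in(\oo(\N)\otimes U_\xi)^S$, where $x_i^0$ is the
identity.

\begin{lem}\label{lem:null}
Let $U$ be a tilting module of $S$ and $0\neq f\in(\oo(\N)\otimes U)^S$. There are
$d\geq1$, a nonzero tilting module $\St$, and a map of bundles
$h\colon U\to U_\xi^{\otimes d}\otimes\End(\St)$ on $\N/S$ such that
$h(f)=\xi^{\otimes d}\otimes\mathrm{id}_\St$.
\end{lem}

\begin{proof}
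The coefficients of $f$ generate a nonzero $S$-stable ideal $I\subset\oo(\N)$. Its zero
locus avoids the dense regular orbit, and $\xi$ vanishes outside that orbit. So for
large $d$ the coefficients of $\xi^{\otimes d}$ lie in $I$. Thus $\xi^{\otimes d}$ is in
the image of evaluation at $f$,
\[
\oo(\N)\otimes U^\vee\otimes U_\xi^{\otimes d}\longrightarrow\oo(\N)\otimes U_\xi^{\otimes d}.
\]
A preimage generates a finite-dimensional $S$-module $Y$, which sits in an exact
sequence $0\to K\to Y\to k\cdot\xi^{\otimes d}\to0$.

It suffices to find $\St$ with $H^1(S,K\otimes\End(\St))=0$, since then
$\xi^{\otimes d}\otimes\mathrm{id}_\St$ lifts to an invariant $h\in Y\otimes\End(\St)$.
In characteristic $0$ take $\St=k$. In characteristic $\ell$ we use the device from
Haboush's theorem and take a Steinberg module for a large power of $\ell$. It is both
tilting and a Weyl module. By the tensor identity and Kempf's vanishing theorem,
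$K\otimes\St$ has a good filtration. Hence $\Ext^1_S(\St,K\otimes\St)=0$
\cite[II.4]{Jan03}.
\end{proof}

We also need the representations that have generic parameter. Let $D$ be a central
division algebra over $E$. Write $\times$ for normalized parabolic induction and $\nu$
for the absolute value of the reduced norm.

\begin{lem}\label{lem:reps}
Let $\sigma_1,\dots,\sigma_t$ be irreducible $k$-representations of groups
$\GL_{a_s}(D)$ whose parameters are irreducible and have generic sum. Then
$\sigma_1\times\dots\times\sigma_t$ is irreducible and does not depend on the order of
the factors. Every irreducible representation of $\GL_a(D)$ with generic parameter is
of this form.
\end{lem}

\begin{proof}
Parameters are compatible with twists, with reduction modulo $\ell$ and with parabolic
induction \cite[\S\S IX.6--7]{FS}. In particular the $\sigma_s$ are supercuspidal.

Let $\sigma$ be supercuspidal with generic parameter. After an unramified twist it is
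defined over $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. In the first
case put $\tilde\sigma=\sigma$. In the second, let $\tilde\sigma$ be a supercuspidal
lift \cite[\S6]{MS}. By \cite[Theorem 1.0.3]{HKW} the parameter of $\tilde\sigma$ is
$\tilde\rho\oplus\dots\oplus\tilde\rho(c-1)$ with $\tilde\rho$ irreducible. Here $c$
is the length of the segment of the Jacquet--Langlands transfer, so that
$\tilde\sigma\times\tilde\sigma\nu^{c}$ is reducible. Genericity forces $c=1$. The
semisimplified reduction of $\tilde\rho$ is either irreducible or contains some
$\rho\oplus\rho(1)$ \cite{Vig01}. So the parameter of $\sigma$ is irreducible.
Moreover $\sigma\times\sigma\nu$ is reducible.

By \cite[Th\'eor\`eme 7.24]{MS}, each supercuspidal $\sigma$ has an unramified
character $\nu_\sigma$ with the following property: a product of supercuspidal
representations is reducible exactly when two of its factors are of the form $\sigma$
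and $\sigma\nu_\sigma$. For $\sigma$ as above we conclude that
$\{\sigma\nu_\sigma^{\pm1}\}=\{\sigma\nu^{\pm1}\}$. Hence the product in the lemma is
irreducible. Its class in the Grothendieck group does not depend on the order. For
the last claim, apply all this to the supercuspidal support.
\end{proof}

\section{Reduction to a single parameter}\label{sec:red}

We use two known results.
\begin{itemize}
\item On each component, $\W$ is a finitely generated projective representation, and
the spectral action gives $Z\cong\End(\W)$. This is local Langlands in families
\cite{Hel,HeM}, in the form of \cite[Lemmas 3.20 and 3.21]{Zou}.
\item If $X$ is compact and $K\subset G_b(E)$ is open and pro-$p$, then
$(i_b^*X)^K$ has finitely generated cohomology over $Z$
\cite[Corollaries 2.4 and 3.5]{DHKM}.
\end{itemize}

For any parameter $\varphi$, let $\D_\varphi\subset\D(\Bun_G,k)$ be the full
subcategory of objects on which the maximal ideal of $\varphi$ acts locally
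nilpotently. The cohomology groups of their stalks are unions of representations of
finite length with parameter $\varphi$ \cite[Lemma 3.17, Corollary 3.18]{Zou}. The
perverse $t$-structure restricts to $\D_\varphi$.

The connective part of $\D_\varphi$ is generated, under colimits and extensions, by the
objects $i_{b!}^\ren\pi$ with $\pi$ irreducible of parameter $\varphi$. Indeed, it is
generated by the tensor products of the $i_{b!}^\ren\cind_K^{G_b(E)}k$ with Koszul
complexes on powers of generators of the maximal ideal. These have bounded cohomology
of finite length.

Now let $\varphi$ be generic. The category $\D_\varphi$ is $R$-linear, and every
tilting module of $S$ is a summand of the restriction of one of $\hG$. By
Lemma~\ref{lem:local}(2), the spectral action therefore extends to a monoidal action
$U*-$ on $\D_\varphi$ of the tilting modules of $S$, regarded as bundles on $\X$ with
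all their $\oo_\X$-linear maps. We will often use the following consequence of the
same lemma.
\begin{equation}\label{eq:fiber}
\begin{gathered}
\text{If $\m$ acts by zero on $X$, then the map $U*X\to U'*X$ induced by}\\
\text{$U\to U'$ depends only on the restriction of $U\to U'$ to $\N/S$.}
\end{gathered}
\end{equation}

\begin{lem}\label{lem:pi}
Let $\varphi$ be generic. There is a unique irreducible representation $\pi_\varphi$ of
$G(E)$ with parameter $\varphi$. We have $\W\otimes^L_Zk\cong i_{1!}\pi_\varphi$ and
$\Hom(\W,\pi_\varphi)=k$. Every representation killed by $\m$ is a direct sum of copies
of $\pi_\varphi$.
\end{lem}

\begin{proof}
A supercuspidal representation is determined by its parameter \cite{Vig01}, so
Lemma~\ref{lem:reps} gives uniqueness. A product of supercuspidal representations has a
Whittaker model, and so does its contragredient \cite[Chapter III]{Vig96}. Hence
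$\Hom(\W,\pi_\varphi)\neq0$. So $\Hom(\W,-)$ is exact and faithful on $\m$-power
torsion representations. It sends $\W\otimes^L_Zk$ to $k$, which proves the second
sentence. If $\m$ kills $\tau$, the evaluation map
$\pi_\varphi\otimes\Hom(\W,\tau)\to\tau$ becomes an isomorphism under $\Hom(\W,-)$, and
so it is one.
\end{proof}

\begin{lem}\label{lem:criterion}
Theorem~\ref{thm:A} holds if the following statements hold for every $k$ and every
generic $\varphi$.
\begin{enumerate}
\item For every tilting module $V$ of $\hG$, the map
$R\Gamma(\Par,V)\otimes_Z^Lk\to\RHom(\W,T_Vi_{1!}\pi_\varphi)$ is an isomorphism.
\item The functors $\RHom(\W,T_V-)$, for $V$ tilting, are jointly conservative on
$\D_\varphi$.
\end{enumerate}
\end{lem}

\begin{proof}
By base change and Zariski descent, we may take $\Lambda=O$ and work over an affine open
$\Spec Z'\subset\Gen$. As $Z'$ is noetherian, an object of a presentable $Z'$-linear
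category is zero if its derived fibers at all geometric points are zero
(compare \cite[\S3]{Zou}).

The tilting modules are compact generators, closed under duals and tensor products,
and their images $T_V\W$ are compact. So the functor is fully faithful if the maps
$R\Gamma(\Par,V)\to\RHom(\W,T_V\W)$ are isomorphisms over $Z'$. By Lemma~\ref{lem:pi}
their fibers are the maps in (1). Next, suppose that $X$ is right orthogonal to all
$T_V\W$. Then so is each fiber $X\otimes^L_{Z'}k$, which lies in $\D_\varphi$. By (2)
these fibers vanish, so $X=0$.
\end{proof}

\section{Eisenstein series and the irreducible case}

From \cite{Zou} we take the case of an irreducible parameter. Write $\mathcal F_{r,d}$
for the semistable bundle of rank $r$ and degree $d$.

\begin{thm}[{\cite[Lemma 4.1, Theorem 4.3, Corollary 4.10]{Zou}}]\label{thm:irr}
Let $\rho$ be irreducible of dimension $r$. The objects of $\D_\rho$ are supported on
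the bundles $\mathcal F_{r,d}$. For each $d$ there is a unique irreducible
representation $\sigma(\rho,d)$ of the automorphism group of $\mathcal F_{r,d}$ with
parameter $\rho$. The standard character of $S=\mathbb G_m$ acts on $\D_\rho$ by a
$t$-exact equivalence, which sends $\sigma(\rho,d)$ to $\sigma(\rho,d+1)$.
\end{thm}

Let $P$ be a standard parabolic with Levi $L=\GL_{n_1}\times\dots\times\GL_{n_t}$. The
stack $\Bun_P$ classifies bundles with an increasing filtration whose graded pieces
have ranks $n_1,\dots,n_t$. It has maps $\mathfrak p$ to $\Bun_G$ and $\mathfrak q$ to
$\Bun_L$. Where the graded pieces have slopes $\mu_s$, it is smooth of dimension
$-\sum_{s<s'}n_sn_{s'}(\mu_s-\mu_{s'})$. Its dualizing complex has a square root
$\IC_P$. This is the pullback of a rank one local system on $\Bun_L$, given by a square
root of the modulus character, shifted by the dimension \cite{HI}. Put
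\[
\Eis_P(B)=\mathfrak p_!(\mathfrak q^*B\otimes\IC_P),\qquad B\in\D(\Bun_L,k).
\]
If $k$ has characteristic $\ell$, these are the operations on \'etale sheaves. If $k$
has characteristic $0$, we use the six functors of \cite{Sch}, base changed along the
$\ell$-adic realization. On $\Bun_G$ they recover the category and the Hecke operators
of \cite{FS}. The arguments in this section, and those cited from \cite{HI}, are the
same in the two cases.

We recall two properties from \cite[\S4]{HI}; see also \cite[\S2]{HHS}.
\begin{itemize}
\item[(E1)] Eisenstein series are transitive and compatible with exterior products.
\item[(E2)] Let $\theta\in B(L)$ be basic with $\mu_1\geq\dots\geq\mu_t$, and let $b$ be
its image in $B(G)$. Then $\Eis_P\,i_{\theta!}$ is normalized parabolic induction from
$L_\theta(E)$ to $G_b(E)$, followed by $i_{b!}^\ren$.
\end{itemize}
The reason for (E2) is that such a filtration refines the Harder--Narasimhan
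filtration.

For Borel subgroups the next statement is \cite[Theorem 6.1]{Ham}. The proof is the
standard one; compare \cite[\S IX.7]{FS}.

\begin{prop}\label{prop:filt}
Let $I$ be a finite set and $V$ a representation of $\hG^I$. Then $T_V\Eis_P(B)$ has a
finite $W_E^I$-equivariant filtration with associated graded
$\Eis_P(T_{V|_{\hL^I}}B)$, graded by the weights of the center of $\hL$. It is natural
in $V$ and $B$ and compatible with fusion. In particular, $\Eis_P$ commutes with the
action of $Z$, which acts on $\D(\Bun_L,k)$ through the spectral center $Z_L$ of $L$.
\end{prop}

\begin{proof}
Let $\mathcal S_V$ be the Satake sheaf. Put $Y=\Bun_P\times_{\Bun_G}\Hck_G^I$, where the
fiber product is taken over the source of the modification. By base change,
$T_V\Eis_P(B)$ is the $!$-pushforward of
$\mathfrak q^*B\otimes\IC_P\otimes\mathcal S_V$ from $Y$ to
$\Bun_G\times(\mathrm{Div}^1)^I$.

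A filtration on the source induces one on the target by saturation. Fixing the change
in the degrees of the graded pieces stratifies $Y$, and only finitely many strata meet
the support of $\mathcal S_V$. The disjoint union of the strata is the stack $\Hck_P^I$
of filtered modifications \cite[\S VI.3]{FS}. Excision gives the filtration.

To find the graded pieces, factor the map from $\Hck_P^I$ as
\[
\Hck_P^I\xrightarrow{\ u\ }\Hck_L^I\times_{\Bun_L}\Bun_P\longrightarrow
\Bun_P\times(\mathrm{Div}^1)^I\longrightarrow\Bun_G\times(\mathrm{Div}^1)^I,
\]
where the fiber product is now taken over the target. The sheaf
$\mathfrak q^*B\otimes\IC_P$ on the source is pulled back from $\Hck_L^I$. The map $u$
is a twisted form of the projection $\mathrm{Gr}_P^I\to\mathrm{Gr}_L^I$, so
$u_!\mathcal S_V$ is the constant term of $\mathcal S_V$. Consider the locus where the
dimension of $\Bun_P$ drops by $e$ from source to target. There, geometric Satake
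identifies the constant term with $\mathcal S_{V|_{\hL^I}}[-e]$, up to the Tate twist
given by the half sum of the roots of the unipotent radical
\cite[\S\S VI.7, VI.9, VI.11]{FS}. The pullbacks of $\IC_P$ from the source and from the
target differ by the inverse shift and twist \cite[Proposition 4.10]{HI}. So base
change and the projection formula give $\Eis_P(T_{V|_{\hL^I}}B)$.

The stratification and the constant term are natural in $\mathcal S_V$ and compatible
with restriction to diagonals. For the last claim, recall that $Z$ is generated by
excursion operators. These are endomorphisms of the identity built from maps of
representations and elements of $W_E^I$, and the filtration for the trivial
representation has a single step.
\end{proof}

\section{Explicit computation of Hecke operators at generic parameters}\label{sec:hecke}

We keep Notation~\ref{notn}. Write weights of $T_S$ as $\lambda=(\lambda_{i,s})$ with
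$1\leq s\leq m_i$, and let $e_{i,s}$ be the standard basis. Let $\lambda^+$ be the
dominant weight in the Weyl orbit of $\lambda$.

Let $b_\lambda$ be the bundle $\bigoplus_{i,s}\mathcal F_{r_i,\lambda_{i,s}}$. Let
$\pi_\lambda$ be the representation of $G_{b_\lambda}(E)$ induced from
$\boxtimes_{i,s}\sigma(\rho_i,\lambda_{i,s})$. For dominant $\lambda$ put
\[
\nabla(\lambda)=i_{b_\lambda!}^\ren\pi_\lambda .
\]
By Lemma~\ref{lem:reps} and Theorem~\ref{thm:irr}, the $\nabla(\lambda)$ are exactly the
objects $i_{b!}^\ren\pi$ with $\pi$ irreducible of parameter $\varphi$. They are pairwise
distinct, because the parameters of the factors of $\pi_\lambda$ determine $\lambda$. We
have $\nabla(0)=i_{1!}\pi_\varphi$.

An ordering of the pairs $(i,s)$ gives a standard parabolic $P$ with Levi
$L=\prod_{i,s}\GL_{r_i}$. Let $\varphi_L$ be the parameter of $L$ with $\rho_i$ in
position $(i,s)$. Its stabilizer is $T_S$. We write $\oo(\mu)*-$ for the action of a
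character $\mu$ of $T_S$ on $\D_{\varphi_L}\subset\D(\Bun_L,k)$. By
Theorem~\ref{thm:irr} it is $t$-exact and adds $\mu$ to the degrees. By
Proposition~\ref{prop:filt}, $\Eis_P$ maps $\D_{\varphi_L}$ to $\D_\varphi$.

\begin{lem}\label{lem:wedge}
Let $B\in\D_{\varphi_L}$ be killed by $\m$. Then $\wedge^jM_i*\Eis_P(B)$ has a finite
filtration with graded pieces $\Eis_P(\oo(e_J)*B)$. Here $J$ runs over the $j$-element
subsets of $\{1,\dots,m_i\}$, and $e_J=\sum_{s\in J}e_{i,s}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:local}(3), choose $g=\sum_{a=1}^Nc_aw_a\in k[W_E]$ that acts over
$\N/S$ as the projector onto the first copy of $M_i$. As an endomorphism of the bundle
$\wedge^j\std$ on $\Par_k$,
\[
\wedge^jg=\sum_{j_1+\dots+j_N=j}c_1^{j_1}\cdots c_N^{j_N}\;
\mathrm{mult}\circ(\wedge^{j_1}w_1\otimes\dots\otimes\wedge^{j_N}w_N)\circ\mathrm{comult}.
\]
Here we use the multiplication and comultiplication of the exterior algebra, which are
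maps of $\hG$-representations. By Proposition~\ref{prop:filt}, $\wedge^jg$ therefore
lifts to an endomorphism of the filtered object $T_{\wedge^j\std}\Eis_P(B)$. On the
associated graded it is given by the same formula for $\hL$.

By \eqref{eq:fiber}, this endomorphism is the projector onto $\wedge^jM_i*\Eis_P(B)$.
On the associated graded it is the projector onto the summand given by
$\wedge^jM_i|_{T_S}=\bigoplus_J\oo(e_J)$. Its mapping telescope is the required filtered
object.
\end{proof}

\begin{lem}\label{lem:swap}
Let $\rho,\rho'$ be irreducible with $\rho\oplus\rho'$ generic. Suppose that
$\rho\not\cong\rho'$, or that $\rho=\rho'$ and $|d-d'|\leq1$. Then
\[
\Eis\bigl(\sigma(\rho,d)\boxtimes\sigma(\rho',d')\bigr)\cong
\Eis\bigl(\sigma(\rho',d')\boxtimes\sigma(\rho,d)\bigr).
\]
\end{lem}

\begin{proof}
Suppose $\rho\not\cong\rho'$. For $d=d'=0$ the claim follows from (E2) and
Lemma~\ref{lem:reps}. The two bundles $M_i$ are line bundles, so they act invertibly.
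By Lemma~\ref{lem:wedge}, one of them raises $d$ by one on both sides, and the other
raises $d'$. This proves the first case.

Now let $\rho=\rho'$ have dimension $r$. We may assume $d'=d+1$. By (E2), the right side
is $\nabla(d+1,d)$. It lives on the stratum $b$ of
$\mathcal F_{r,d+1}\oplus\mathcal F_{r,d}$, where $\langle2\rho_G,\nu_b\rangle=r$. Let
$X$ be the left side. It is supported on extensions
\[
0\to\mathcal F_{r,d}\to\mathcal E\to\mathcal F_{r,d+1}\to0,
\]
whose slopes lie in $[d/r,(d+1)/r]$. Since $X$ has parameter $\rho\oplus\rho$, it is
also supported on bundles of the form $\mathcal F_{r,a}\oplus\mathcal F_{r,a'}$. So its
only possible nonzero stalk is at $b$.

If $\mathcal E\cong\mathcal F_{r,d+1}\oplus\mathcal F_{r,d}$, the extension splits.
Indeed, the kernel of the composite
$\mathcal F_{r,d+1}\to\mathcal E\to\mathcal F_{r,d+1}$ is semistable of slope $(d+1)/r$
and embeds in $\mathcal F_{r,d}$, so it is zero. Thus the relevant fiber of
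$\mathfrak p$ over $b$ is the Banach--Colmez space
$\Hom(\mathcal F_{r,d},\mathcal F_{r,d+1})$, of dimension $r$. Its compactly supported
cohomology is one-dimensional and lies in degree $2r$, while $\IC_P$ contributes the
shift $[r]$. Hence $i_b^{\ren*}X$ lies in degree $0$ and is a twist of
$\sigma(\rho,d+1)\boxtimes\sigma(\rho,d)$ by a character. It is irreducible with
parameter $\rho\oplus\rho$, so $X\cong\nabla(d+1,d)$.
\end{proof}

For any weight $\lambda$, put
$\Eis(\lambda)=\Eis_P(\boxtimes_{i,s}\sigma(\rho_i,\lambda_{i,s}))$, using an ordering in
which $(i,s)$ always precedes $(i,s+1)$. By (E1) and the first case of
Lemma~\ref{lem:swap}, it does not depend on this ordering. If $\lambda$ is dominant we
can order by decreasing slope, and (E2) gives $\Eis(\lambda)\cong\nabla(\lambda)$. More
generally,
\begin{equation}\label{eq:sort}
\Eis(\lambda+e_J)\cong\nabla((\lambda+e_J)^+)\qquad\text{for $\lambda$ dominant.}
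\end{equation}
To see this, note that $\lambda+e_J$ becomes dominant after sorting within each run of
equal entries of $\lambda$. This only exchanges neighbouring entries $d$ and $d+1$ with
the same $i$, which is the second case of Lemma~\ref{lem:swap}.

Let $\G\subset\D_\varphi$ consist of the objects with finite support whose stalks are
representations of finite length in degree $0$. It is closed under summands and
extensions. By excision, its objects are iterated extensions of the $\nabla(\lambda)$.
For $X\in\G$, let $[X:\lambda]$ be the multiplicity of $\pi_\lambda$ in the stalk at
$b_\lambda$.

\begin{thm}\label{thm:hecke}
Let $U$ be a tilting module of $S$, with weight spaces $U_\mu$. Then $U*-$ preserves
$\G$ and is $t$-exact on $\D_\varphi$. For dominant $\lambda$ and $\lambda'$,
\[
[U*\nabla(\lambda):\lambda']=\sum_{(\lambda+\mu)^+=\lambda'}\dim U_\mu .
\]
\end{thm}

\begin{proof}
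For $U=\wedge^jM_i$, Lemma~\ref{lem:wedge} and \eqref{eq:sort} show that
$U*\nabla(\lambda)\in\G$ and give the formula. In particular $\det M_i$ permutes the
$\nabla(\lambda)$, so the same statements hold for its inverse. Taking tensor products,
sums and summands, we see that every tilting module preserves $\G$.

Identify the free abelian group on the $\nabla(\lambda)$ with the Weyl group
coinvariants of $\mathbb Z[X^*(T_S)]$. The formula says that $U$ acts by multiplication
by its character. This holds for the $\wedge^jM_i$ and the $\det M_i^{-1}$. By highest
weights, they generate the split Grothendieck ring of tilting modules, so it holds for
all $U$.

The $\nabla(\lambda)$ generate the connective part of $\D_\varphi$, so $U*-$ is right
$t$-exact. Its left adjoint $U^\vee*-$ is also right $t$-exact, so $U*-$ is $t$-exact.
\end{proof}

\section{Proof of the equivalence}\label{sec:proof}

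We verify the two conditions of Lemma~\ref{lem:criterion}. Let $U$ be a tilting module
of $S$. By \eqref{eq:fiber}, a section $f\in(\oo(\N)\otimes U)^S$ defines a map
\[
f_\nabla\colon\nabla(0)\longrightarrow U*\nabla(0).
\]
Call $f$ \emph{active} if $f_\nabla\neq0$. We will show that every nonzero section is
active.

\begin{lem}\label{lem:prime}
A tensor product of active sections is active.
\end{lem}

\begin{proof}
Let $f$ and $f'$ be active sections of $U$ and $U'$. By adjunction, $f_\nabla$ is a
nonzero map from $\pi_\varphi$ to the stalk of $U*\nabla(0)$ at $1$. This stalk lies in
degree $0$ and $\pi_\varphi$ is irreducible, so the map is injective. All other stalks
of $\nabla(0)$ vanish. Hence the cone of $f_\nabla$ lies in $\G$.

By Theorem~\ref{thm:hecke}, the source, target and cone of $U'*f_\nabla$ lie in $\G$.
So $U'*f_\nabla$ is injective on stalks. Therefore
$(f'\otimes f)_\nabla=(U'*f_\nabla)\circ f'_\nabla$ is nonzero on the stalk at $1$.
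\end{proof}

\begin{lem}\label{lem:regular}
For each $i$, the section $x_i^{m_i-1}$ of $\End(M_i)$ is active.
\end{lem}

\begin{proof}
By adjunction, we must show that $x_i^{m_i-1}$ is a nonzero endomorphism of
$M_i*\nabla(0)$. If $m_i=1$ it is the identity of a nonzero object, so assume $m_i>1$.
Choose $g\in k[W_E]$ as in Lemma~\ref{lem:local}(3), with $a=m_i-1$. It suffices to show
that $g$ is nonzero on $T_\std\nabla(0)$.

Choose an ordering in which $(i,1)$ comes first. Let $R_L$ be the completed local ring
of $Z_L\otimes_O k$ at $\varphi_L$. In the coordinates of Lemma~\ref{lem:local}, the map
of parameter stacks from $L$ to $G$ is the inclusion of the diagonal matrices in $\s$.
So $C=R_L/\m R_L$ is the tensor product of the coinvariant algebras of the symmetric
groups on $m_j$ letters, for all $j$. Let $y\in C$ be the first diagonal entry of $x_i$.
Then $y^{m_i-1}\neq0$, in every characteristic.

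Put $B=\W_L\otimes_{Z_L}C$, with the underived tensor product. It is a representation of
$L(E)$ of finite length. The algebra $C$ acts faithfully on it, since
$\Hom(\W_L,B)=C$. The object $\Eis_P(B)$ is a representation of $G(E)$ killed by $\m$. By
Lemma~\ref{lem:pi} it is a direct sum of copies of $\nabla(0)$. So it suffices to show
that $g$ is nonzero on $T_\std\Eis_P(B)$.

By Proposition~\ref{prop:filt}, this object has a $g$-stable filtration with graded
pieces $\Eis_P(\oo(e_{j,s})*B)^{\oplus r_j}$. Each is an iterated extension of copies of
$\Eis(e_{j,s})$, so it lies in $\G$ by \eqref{eq:sort}. Thus on every stalk we obtain a
filtration of a representation by $g$-stable subrepresentations. On one copy of
$\Eis_P(\oo(e_{i,1})*B)$, the element $g$ acts as $y^{m_i-1}$. By (E2), the stalk of this
copy is parabolically induced from $\oo(e_{i,1})*B$. Since $\oo(e_{i,1})*-$ is an
$R_L$-linear equivalence and parabolic induction is faithful, $y^{m_i-1}$ is nonzero on
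that stalk.
\end{proof}

\begin{prop}\label{prop:ff}
For every tilting module $U$ of $S$, the natural map
\[
(\oo(\N)\otimes U)^S\longrightarrow\RHom(\W,U*\nabla(0))
\]
is an isomorphism.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:hecke} and Lemma~\ref{lem:pi}, the target lies in degree $0$ and has
dimension $[U*\nabla(0):0]=\dim U^{T_S}$. By Lemma~\ref{lem:local}(2), the source has the
same dimension. The map sends $f$ to the composite of $f_\nabla$ with the surjection
$\W\to\nabla(0)$. So it suffices to show that every $f\neq0$ is active.

Choose $d$, $\St$ and $h$ as in Lemma~\ref{lem:null}. The section $\mathrm{id}_\St$ is
active, because $\St*\nabla(0)\neq0$ by the multiplicity formula. By
Lemmas~\ref{lem:prime} and~\ref{lem:regular}, the section
$h(f)=\xi^{\otimes d}\otimes\mathrm{id}_\St$ is active. By Lemma~\ref{lem:local}(2), $h$
lifts to $\X$. Hence $h(f)_\nabla$ factors through $f_\nabla$, and $f$ is active.
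\end{proof}

\begin{prop}\label{prop:cons}
The functors $\RHom(\W,T_V-)$, for $V$ a tilting module of $\hG$, are $t$-exact and
jointly conservative on $\D_\varphi$.
\end{prop}

\begin{proof}
They are $t$-exact by Theorem~\ref{thm:hecke}, since $\W$ is projective and its stratum
is open. The $t$-structure is non-degenerate, so it suffices to detect a nonzero object
$X$ of the heart. The $\nabla(\lambda)$ generate the connective part, so there is a
nonzero map $\nabla(\lambda)\to X$ for some $\lambda$.

Let $U$ be the indecomposable tilting module of highest weight $\lambda$. The
$\nabla(\mu)$ that occur in $U*\nabla(0)$ satisfy $\mu\leq\lambda$, and $\nabla(\lambda)$
occurs. The squared length of the Newton point of $b_\mu$ is
$\sum\mu_{i,s}^2/r_i$. For $\mu<\lambda$ it is strictly smaller than for $\lambda$, and
it can only increase under specialization in $\Bun_G$. Hence $b_\lambda$ is closed in the
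support of $U*\nabla(0)$, and the stalk there is an iterated extension of copies of
$\pi_\lambda$.

We obtain a map $U*\nabla(0)\to\nabla(\lambda)$ that is surjective on stalks. Its fiber
is connective, so its composite with $\nabla(\lambda)\to X$ is nonzero. By adjunction, the
stalk of $U^\vee*X$ at $1$ is a nonzero representation. By Lemma~\ref{lem:pi} it receives
a nonzero map from $\W$. Finally, $U^\vee$ is a summand of $V|_S$ for some tilting module
$V$ of $\hG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:local}(2), condition (1) of Lemma~\ref{lem:criterion} is
Proposition~\ref{prop:ff} for $U=V|_S$. Condition (2) is Proposition~\ref{prop:cons}.
\end{proof}

\section{$t$-exactness}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We work over an affine open of $\Gen$. By adjunction, it suffices to show that all $T_V$
with $V$ tilting are right $t$-exact. The generators of the connective part over
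$\Lambda$ come from $O$ by base change. So we must show that the stalks of
$X=T_Vi_{b!}^\ren\cind_K^{G_b(E)}O$ have no cohomology in positive degrees over $\Gen$.

The object $X$ is compact. So the invariants of its stalks under open pro-$p$ subgroups
are bounded complexes with finitely generated cohomology over $Z$. By Nakayama's lemma
applied to the top cohomology group, it is enough that $X\otimes_Z^Lk$ be connective for
every generic $\varphi$. This object is the image under $T_V$ of a connective object of
$\D_\varphi$, so Theorem~\ref{thm:hecke} applies.

It follows that the functors $\RHom(T_V\W,-)$ are $t$-exact. They are jointly
conservative by Theorem~\ref{thm:A}. Hence an object $X$ lies in degrees $\geq0$ if and
only if all $\RHom(T_V\W,X)$ do. Under the equivalence, this is the definition of the
coconnective part on the spectral side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
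By Lemma~\ref{lem:nilp} and Theorem~\ref{thm:hecke}, it remains to show that (3) implies
(1). Suppose that $\varphi=\rho\oplus\rho(1)\oplus\varphi'$ with $\rho$ irreducible, and
that $T_\std$ is $t$-exact on $\D_\varphi$. Its left adjoint $T_{\std^\vee}$ is then
right $t$-exact.

Put $h=2\dim\rho$. Let $c\in B(\GL_h)$ be the bundle $\oo(1/h)$, with automorphism group
$D^\times$. Consider the functors
\[
F=i_c^*T_\std i_{1!},\qquad F'=i_1^*T_{\std^\vee}i_{c!}
\]
between the complexes of representations of $\GL_h(E)$ and of $D^\times$ with parameter
$\rho\oplus\rho(1)$. Every subsheaf of colength one in $\oo(1/h)$ is trivial. Hence
$T_{\std^\vee}i_{c!}=i_{1!}F'$, and $F'$ is left adjoint to $F$.

We claim that $F$ and $F'$ are right t-exact. For $n=h$ this is immediate. Otherwise,
choose an irreducible representation $\tau_0$ with parameter $\varphi'$ on the stratum
of $\oo(3)^{n-h}$. Let $\tau$ be connective with parameter $\rho\oplus\rho(1)$. By (E2),
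$X=\Eis(\tau_0\boxtimes i_{1!}\tau)$ is a connective object of $\D_\varphi$. By
Proposition~\ref{prop:filt}, $T_\std X$ has the two graded pieces
\[
\Eis(T_\std\tau_0\boxtimes i_{1!}\tau)\qquad\text{and}\qquad
\Eis(\tau_0\boxtimes T_\std i_{1!}\tau).
\]
All slopes that occur in the first factor are at least $2$, and those in the second are
at most $1$. So all the extensions involved split. By degrees, only the second piece has
a stalk at $\oo(3)^{n-h}\oplus\oo(1/h)$. By (E2) and excision, that stalk is
$\tau_0\boxtimes F(\tau)$. Thus $F(\tau)$ is connective. The same argument with
$T_{\std^\vee}$ and $i_{c!}$ applies to $F'$. This proves the claim, and so $F$ is
$t$-exact.

After an unramified twist, $\sigma(\rho,0)$ is defined over $\overline{\mathbb Q}_\ell$
or $\overline{\mathbb F}_\ell$. Let $\tilde\sigma$ be this representation or a
supercuspidal lift of it, as in Lemma~\ref{lem:reps}. Let $\tau_1$ and $\tau_2$ be the
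two constituents of $\tilde\sigma\times\tilde\sigma\nu$, with $\tau_1$ essentially
square-integrable. By \cite[Theorem 6.5.2]{HKW}, the character of the virtual
representation $F(\tau_j)$ is $(-1)^{h-1}h$ times the transfer of the character of
$\tau_j$ from the elliptic elements. A proper parabolic induction has character zero on
these elements. So
\[
[F(\tau_1)]=-[F(\tau_2)]=\pm h\,[\mathrm{JL}(\tau_1)].
\]
Hence, for one $j$ and a small open pro-$p$ subgroup $K\subset D^\times$, the complex
$F(\tau_j)^K$ has negative Euler characteristic.

In characteristic $0$ this contradicts the $t$-exactness of $F$. In characteristic
$\ell$, choose a lattice in $\tau_j$. Hecke operators preserve admissibility
\cite[Theorem IX.2.2]{FS}, so the $K$-invariants of $F$ of this lattice form a perfect
complex. Its reduction has the same negative Euler characteristic, which is again a
contradiction.
\end{proof}

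\section{Applications}

The first application concerns the cohomology of local shtuka spaces. It is
Theorem~\ref{thm:hecke} for $U=V|_S$.

\begin{cor}
Let $V$ be a tilting module of $\hG$ over $k$, for example a minuscule representation.
Let $\pi$ be an irreducible representation of $G_b(E)$ such that $i_{b!}^\ren\pi$ has
generic parameter. Then for every $b'\in B(G)$, the complex
$i_{b'}^{\ren*}T_Vi_{b!}^\ren\pi$ is concentrated in degree $0$. Its constituents are
given by the formula of Theorem~\ref{thm:hecke}.
\end{cor}

\begin{cor}
Let $\varphi'\colon W_E\to\GL_n(k)$ be a continuous representation with generic
semisimplification. Then there is a nonzero perverse Hecke eigensheaf with eigenvalue
$\varphi'$.
\end{cor}

\begin{proof}
Let $x\colon\Spec k\to\Par_k^\gen$ be the corresponding point, and let $x_*$ be the right
adjoint of $x^*$ on ind-perfect complexes. By the projection formula, the image of $x_*k$
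under Theorem~\ref{thm:A} is an eigensheaf. The complexes $\RHom(V,x_*k)=x^*V^\vee$ lie in
degree $0$. So this image is nonzero, and it is perverse by the proof of
Theorem~\ref{thm:B}.
\end{proof}

The last application extends \cite[Theorem 8.5]{Zou} from parameters of
Langlands--Shahidi type to all generic parameters; compare \cite[Conjecture 6.6]{HL}.

\begin{cor}
Let $(\mathbf G,\mathbf X)$ be a PEL Shimura datum of type A, of dimension $d$, with
$\mathbf G_{\mathbb Q_p}=\prod_j\mathrm{Res}_{E_j/\mathbb Q_p}\GL_{n_j}$ and all
$E_j/\mathbb Q_p$ unramified. Assume the hypotheses of \cite[Theorem 8.5]{Zou} on the
datum, including \cite[Assumption 1.10]{HL}, which holds in the compact case. Let
$\varphi=(\varphi_j)$ be a parameter over $\overline{\mathbb F}_\ell$ with every
$\varphi_j$ generic. Then, at infinite level at $p$,
\[
H^i_c(\mathcal S(\mathbf G,\mathbf X)_{K^p,\mathbb C_p},\overline{\mathbb F}_\ell)_\varphi=0
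\qquad\text{for }i>d.
\]
\end{cor}

\begin{proof}
By \cite[\S3]{HL}, the complex $R\Gamma_c$ has a finite filtration with graded pieces
$i_1^*T_\mu X_b[-d]$, up to a Tate twist. Here each $X_b$ is the extension by zero of a
complex on the stratum $b$, and it is connective by Artin vanishing on Igusa varieties.
The cocharacter $\mu$ is minuscule. So, after forgetting the Weil group action, $T_\mu$ is
a composite of minuscule Hecke operators for the groups $\GL_{n_j}$ over $E_j$
\cite[\S IX.6]{FS}. The connective part for a product of groups is generated by exterior
products of connective objects. By Theorem~\ref{thm:B}, $T_\mu$ is therefore right
$t$-exact after localization at $\varphi$. So each localized graded piece lies in degrees
$\leq d$.
\end{proof}

\end{document}
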